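\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}

\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\I}{\mathfrak{I}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\widetilde{\mathrm{Ric}}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\title{Exponential convergence to equilibrium\\ for the hyperbolic $\Phi^4_2$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The stochastic damped wave equation with a Wick-ordered cubic nonlinearity in two space dimensions is considered. Its Gibbs measure is known to be ergodic, but to our knowledge no rate of convergence has been obtained. We show that on every torus, and for all values of the coupling constant, the mass and the friction, the convergence is exponential both in $L^2$ and in relative entropy. The $L^2$ rate is independent of the volume throughout the high temperature phase, and this range is optimal. The model is treated as a kinetic Fokker-Planck equation on the space of fields, and the proof uses modified entropy functionals. The Bakry-Emery-Ricci curvature of the model is unbounded below. The usual pointwise curvature bound is therefore replaced by local, integrated bounds, which follow from correlation inequalities.
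\end{abstract}

\section{Introduction}

A field in contact with a heat bath is expected to relax to its Gibbs distribution. How fast this happens depends on the way the bath acts on the field. The simplest singular example is the overdamped equation
\begin{equation}\label{parabolic}
\partial_t\ph=\Delta\ph-m\ph-\lambda\,\wick{\ph^3}+\sqrt2\,\xi
\end{equation}
on a two-dimensional torus, where $\lambda>0$, $m\in\R$, $\xi$ is space-time white noise and $\wick{\ph^3}$ is the Wick-ordered cube~\cite{DPD}. Its equilibrium is the $\Phi^4_2$ measure. Here the noise acts on all variables, so the entropy dissipation is the full Fisher information, and a logarithmic Sobolev inequality gives exponential decay at once. Tsatsoulis and Weber~\cite{TW} proved exponential convergence for~\eqref{parabolic}. Bauerschmidt and Dagallier~\cite{BD} proved the logarithmic Sobolev inequality, with a constant independent of the volume in the whole high temperature phase.

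If the field has inertia, \eqref{parabolic} is replaced by
\begin{equation}\label{wave}
\partial_t^2\ph+\gamma\,\partial_t\ph=\Delta\ph-m\ph-\lambda\,\wick{\ph^3}+\sqrt{2\gamma}\,\xi\:,\qquad\gamma>0\:.
\end{equation}
This is the hyperbolic $\Phi^4_2$ model, or canonical stochastic quantization equation~\cite{RSS}. It is harder than~\eqref{parabolic} for two reasons. The noise acts only on the momentum $p=\partial_t\ph$, and the linear flow does not smooth the initial data. Local solutions of singular wave equations of this type were constructed in~\cite{GKO}. Global solutions of~\eqref{wave} and the invariance of the Gibbs measure were obtained in~\cite{GKOT} on the torus and in~\cite{OTWZ} on the plane. Tolomeo~\cite{Tol} proved that on the torus the Gibbs measure is ergodic, and that it is the only invariant measure in a large class. His theorem holds for general polynomial nonlinearities, but gives no rate. We know of no rate for~\eqref{wave}, even on a fixed torus at small coupling.

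In this paper we prove exponential convergence for~\eqref{wave}. Our argument resembles the geometric form of the entropy method~\cite{Vil} given by Calogero~\cite{Cal} for kinetic Fokker-Planck equations. One adds to the entropy a mixed term
\[
\I_{xp}[h]=\int g(\A h,\nabla_ph)\,d\nu\:,
\]
where $h$ is the density with respect to the equilibrium $\nu$, $g$ is the metric defined by the diffusion, and $\A h$ is a modified gradient in the position variable. The time derivative of $\I_{xp}$ supplies the missing dissipation. The remaining terms are expressed through the curvature, and a logarithmic Sobolev inequality closes the estimate.

In~\cite{Cal} the Bakry-Emery-Ricci tensor~\cite{BE} is assumed to be bounded pointwise. On a lattice of spacing $\eps$, the relevant tensor for~\eqref{wave} is
\[
\Ric=-\Delta+m+3\lambda(\ph^2-c_\eps)\:,\qquad c_\eps\sim\frac1{2\pi}\log\frac1\eps\:,
\]
and no such bound is uniform in $\eps$. For the same reason the rates in~\cite{CLW}, which require only a lower bound on the Hessian, vanish in the continuum limit. Our main observation is that the curvature is rarely very negative on any given unit square. We prove that its negative part $K_B$ on a unit square $B$ has all exponential moments, uniformly in the lattice spacing and in the volume. Applying the logarithmic Sobolev inequality one square at a time, we obtain
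\begin{equation}\label{introcurv}
\int\Ric(Z,Z)\,d\mu\geq-\frac12\int|\nabla Z|^2\,d\mu-\kappa\int|Z|^2\,d\mu
\end{equation}
for all vector fields $Z$, where $\mu$ is the $\Phi^4_2$ measure. The first term on the right is absorbed in Bochner's formula. For the entropy we use a nonlinear counterpart of~\eqref{introcurv}: the potential is convex up to a random error whose mean is proportional to the volume. This gives entropy decay up to an additive constant, which is then removed with the help of the $L^2$ estimate.

Several tools are borrowed. The modified gradient used in $L^2$ is that of H\'erau~\cite{Her} and of Dolbeault, Mouhot and Schmeiser~\cite{DMS}. The one used for the entropy is the optimal transport corrector introduced by Lu~\cite{Lu} for convex potentials, and Lemma~\ref{dixp} is his computation with the convexity error retained. A logarithmic Sobolev inequality is used in~\cite{BFLS} to control an unbounded Hessian, at the price of a logarithm of the dimension; see also~\cite{CGMZ} for unbounded Hessians in fixed dimension. The estimate of $K_B$ is in the spirit of Nelson's bound~\cite{Nel}, and the removal of the additive constant is an analogue of Rothaus' lemma~\cite{Ro}. What is new is the curvature theory of Section~\ref{curvature} and the resulting estimates, which are uniform in the cutoff.

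The main result is stated in Section~\ref{mainresult} for the lattice model. It is applied to~\eqref{wave} in Section~\ref{appl} and proved in Section~\ref{proof}. Our method is limited to the quartic interaction, and it concerns initial laws that have a density with respect to the equilibrium. We do not prove that the rate for the entropy is independent of the volume.

\section{Set-up}\label{setup}

Let $\ell,n\geq1$ be integers, $\eps=2^{-n}$ and $\Lambda=\eps\Z^2/\ell\Z^2$. For $A\subset\Lambda$ we write $\int_Af=\eps^2\sum_{x\in A}f(x)$ and $|A|=\int_A1$. The lattice gradient is denoted by $\partial$. In an integral of $\partial f$ over a square, only the bonds inside that square are counted.

The lattice Laplacian has symbol $-\omega(k)^2$, where $k\in\frac{2\pi}\ell\Z^2\cap(-\frac\pi\eps,\frac\pi\eps]^2$ and $\omega(k)\geq2|k|/\pi$. Thus, uniformly in $\eps$ and $\ell$,
\begin{equation}\label{sum}
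\ell^{-2}\sum_k(1+\omega(k)^2)^{-s}\leq C_s\:,\qquad s>1\:.
\end{equation}
We set $c_\eps=\ell^{-2}\sum_k(1+\omega(k)^2)^{-1}$ and $q=\ph^2-c_\eps$.

The space of fields is $\M=\R^\Lambda$, with the flat metric $g(\psi,\psi)=|\psi|^2=\int_\Lambda\psi^2$. Its dimension is denoted by $N$. The operators $\nabla=\nabla_\ph$, $\nabla_p$, $\Delta_p$ and $\mathrm{div}$ refer to $g$, and tensors carry the Hilbert-Schmidt norm. Fix $\lambda>0$ and $\bar m>0$. For $|m|\leq\bar m$ let
\[
U(\ph)=\int_\Lambda\Big(\frac12|\partial\ph|^2+\frac\lambda4\ph^4+\frac{m-3\lambda c_\eps}2\ph^2\Big)\:,
\]
and define the probability measures
\[
d\mu\propto e^{-U}d\ph\:,\qquad d\nu\propto e^{-U-|p|^2/2}\,d\ph\,dp\:.
\]
The lattice version of~\eqref{wave} is
\begin{equation}\label{sde}
d\ph=p\,dt\:,\qquad dp=-\nabla U\,dt-\gamma p\,dt+\sqrt{2\gamma}\,dW\:,
\end{equation}
where $W$ is a standard Brownian motion in $(\M,g)$. The density $h$ of its law with respect to $\nu$ satisfies
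\begin{equation}\label{maineq}
\partial_th+Th=\gamma Lh\:,
\end{equation}
where
\[
T=p\cdot\nabla-\nabla U\cdot\nabla_p\:,\qquad L=\Delta_p-p\cdot\nabla_p\:.
\]
Equation~\eqref{maineq} defines a Markov semigroup which preserves $\nu$. If $h_{\rm in}\in L^2(\nu)$, then for $t>0$ the function $h\,e^{-U/2-|p|^2/4}$ is of Schwartz class and depends smoothly on $t$, see~\cite{HN}. We use this regularity only qualitatively.

Let $H=\nabla^*\nabla$ in $L^2(\mu)$; it is essentially self-adjoint on $C_c^\infty$. The Bakry-Emery-Ricci tensor of $(\M,g,\mu)$ is the Hessian of $U$,
\[
\Ric(\psi,\psi)=\int_\Lambda\big(|\partial\psi|^2+(m+3\lambda q)\psi^2\big)\:,
\]
and for $w\in C_c^\infty$ Bochner's formula reads
\begin{equation}\label{bochner}
\int(Hw)^2\,d\mu=\int|\nabla^2w|^2\,d\mu+\int\Ric(\nabla w,\nabla w)\,d\mu\:.
\end{equation}

Let $\langle\cdot\rangle$ be the expectation under $\mu$ and $G(x,y)=\langle\ph_x\ph_y\rangle$. We write
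\[
\hat G(k)=\int_\Lambda G(0,x)e^{-ikx}\:,\qquad\chi=\hat G(0)\:.
\]
The number $\chi$ is the susceptibility. We need the following classical inequalities~\cite{SG,New,FSS,GJ}.

\begin{Lemma}\label{classical}
\begin{itemize}
\item[(i)] (Griffiths, Lebowitz) Even if $m$ depends on the site, $G\geq0$ and
\[
0\leq\langle\ph_x\ph_y\ph_z^2\rangle-G(x,y)G(z,z)\leq2G(x,z)G(z,y)\:.
\]
\item[(ii)] (Newman) If $f\geq0$ and $X=\int_\Lambda f\ph$, then $\langle e^{sX}\rangle\leq e^{s^2\langle X^2\rangle/2}$ for all $s\in\R$.
\item[(iii)] (Infrared bound) $0\leq\hat G(k)\leq\omega(k)^{-2}$ for $k\neq0$.
\end{itemize}
\end{Lemma}

\section{Main result}\label{mainresult}

For a probability density $h$, the entropy and its dissipation are
\[
\D[h]=\int h\log h\,d\nu\:,\qquad\I_{pp}[h]=\int\frac{|\nabla_ph|^2}h\,d\nu\:.
\]
We make one assumption, which concerns only the equilibrium.

\begin{assumption}\label{lsi}
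There is $\alpha>0$ such that, for all Lipschitz functions $F$ on $\M$,
\[
\mathrm{Ent}_\mu(F^2):=\Big\langle F^2\log\frac{F^2}{\langle F^2\rangle}\Big\rangle\leq\frac2\alpha\,\langle|\nabla F|^2\rangle\:.
\]
\end{assumption}

By the theorem of Bauerschmidt and Dagallier~\cite{BD}, if $\chi\leq\bar\chi$, then Assumption~\ref{lsi} holds with $\alpha$ depending only on the coupling constant, the mass parameter and $\bar\chi$.\footnote{The counterterm in~\cite{BD} contains a further term, which in two dimensions is bounded and converges as $\eps\to0$. It can be absorbed in $m$. This is why we allow $m$ to vary in a bounded set.} In particular, for all values of the parameters and each fixed $\ell$, it holds uniformly in $\eps$. It holds uniformly in both $\eps$ and $\ell$ in the \emph{high temperature phase}, which is defined by $\sup_{\eps,\ell}\chi<\infty$.

From now on $c,C$ denote positive constants that depend only on $\lambda,\bar m,\alpha$. The constants $c_\gamma,C_\gamma$ may also depend on $\gamma$. None of them depends on $\eps$ or $\ell$.

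\begin{Theorem}\label{maintheo}
Let Assumption~\ref{lsi} hold, and let $h$ solve~\eqref{maineq} with a probability density $h_{\rm in}$ as initial datum. Then for all $t\geq0$
\begin{align}
\|h(t)-1\|_{L^2(\nu)}&\leq2\exp\Big(-\frac{c\,\gamma\,t}{1+\gamma^2}\Big)\|h_{\rm in}-1\|_{L^2(\nu)}\:,\label{L2}\\
\D[h(t)]&\leq C_\gamma\big(e^{-c_\gamma t}\,\D[h_{\rm in}]+\ell^2\big)\:,\label{defect}\\
\D[h(t)]&\leq2\,e^{-c_\gamma t/\ell^2}\,\D[h_{\rm in}]\:.\label{entropy}
\end{align}
\end{Theorem}

\begin{Remark}
A bound on $\chi$ is necessary. Let $\mathcal L=T+\gamma L$ and suppose that the semigroup at time $t_0$ has norm at most $1/2$ on functions of mean zero. The same is then true of its adjoint $e^{t_0\mathcal L}$. Hence every $F$ of mean zero satisfies
\begin{equation}\label{test}
\|F\|\leq2\|F-e^{t_0\mathcal L}F\|\leq2t_0\|\mathcal LF\|\:.
\end{equation}
For $F=\ell^{-1}\int_\Lambda\ph$ we have $\|F\|^2=\chi$ and $\|\mathcal LF\|=1$, so $\chi\leq4t_0^2$. Thus the $L^2$ convergence is exponential uniformly in $\eps$ and $\ell$ \emph{if and only if} the parameters lie in the high temperature phase.
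\end{Remark}

\begin{Remark}
The dependence on $\gamma$ in~\eqref{L2} is sharp. If $F$ is the centred total energy, then $\|\mathcal LF\|^2=2\gamma^2N\leq4\gamma^2\|F\|^2$. If $F=\ell^{-1}\int_\Lambda(\ph+p/\gamma)$, then Lemma~\ref{twopoint} below and its proof give $\|F\|\geq c$ and $\|\mathcal LF\|\leq C/\gamma$. By~\eqref{test}, $t_0\geq c(\gamma+\gamma^{-1})$.
\end{Remark}

\section{Application to the stochastic wave equation}\label{appl}

Consider~\eqref{wave} on $\R^2/\ell\Z^2$. Let $\mu_0$ be the Gaussian measure with covariance $(1-\Delta)^{-1}$, with respect to which Wick powers are taken. Let
\[
d\mu_\infty=\mathcal Z^{-1}e^{-V}d\mu_0\:,\qquad V=\int\Big(\frac\lambda4\wick{\ph^4}+\frac{m-1}2\wick{\ph^2}\Big)\:,
\]
and let $\nu_\infty$ be the product of $\mu_\infty$ with the law of spatial white noise.

Solutions are understood as in~\cite{GKOT}. One writes $\ph=z+v$, where $z$ solves
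\[
(\partial_t^2+\gamma\partial_t+1-\Delta)z=\sqrt{2\gamma}\,\xi
\]
with the initial data of $\ph$. The remainder $v\in C_tH^{1-\delta}$, with $\delta>0$ small, has zero initial data and solves
\begin{equation}\label{dpd}
(\partial_t^2+\gamma\partial_t+1-\Delta)v=-\lambda\big(v^3+3zv^2+3\,\wick{z^2}\,v+\wick{z^3}\big)-(m-1)(z+v)\:.
\end{equation}
For $\nu_\infty$-almost all data there is almost surely a unique global solution $\mathbf u=(\ph,\partial_t\ph)$, and $\nu_\infty$ is invariant. The parameters are normalized in~\cite{GKOT}; existence and uniqueness for general parameters also follow from Appendix~\ref{limit}.

\begin{Theorem}\label{continuum}
Let $\lambda>0$, $m\in\R$, $\gamma>0$ and $\ell\geq1$ be arbitrary. There are $\theta_1,\theta_2>0$ such that the following holds.
\begin{itemize}
\item[(i)] If $\mathbf u(0)$ has law $\nu_\infty$, then for all $F_1,F_2\in L^2(\nu_\infty)$
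\[
\big|\mathrm{Cov}\big(F_1(\mathbf u(0)),F_2(\mathbf u(t))\big)\big|\leq2e^{-\theta_1t}\sqrt{\mathrm{Var}\,F_1\ \mathrm{Var}\,F_2}\:.
\]
In the high temperature phase $\theta_1$ can be chosen independently of $\ell$.
\item[(ii)] If $\mathbf u(0)$ has a density $h_{\rm in}$ with respect to $\nu_\infty$, then the density $h(t)$ of $\mathbf u(t)$ satisfies
\[
\int h(t)\log h(t)\,d\nu_\infty\leq2e^{-\theta_2t}\int h_{\rm in}\log h_{\rm in}\,d\nu_\infty\:.
\]
\end{itemize}
\end{Theorem}

\begin{proof}
By~\cite{BD}, Theorem~\ref{maintheo} applies uniformly as $\eps\to0$. By Proposition~\ref{conv} in Appendix~\ref{limit}, the stationary solutions of~\eqref{sde} converge in law to the stationary solution of~\eqref{wave}. If $F_1,F_2$ are bounded continuous functions of finitely many Fourier modes, (i) is the limit of~\eqref{L2}. Such functions are dense in $L^2(\nu_\infty)$, so (i) holds in general.

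Let $h_{\rm in}$ be a positive function of the same type, and start~\eqref{sde} from its normalization with respect to $\nu$. The initial entropies converge, and the laws at time $t$ converge weakly. Relative entropy is jointly lower semicontinuous in its two arguments, so~\eqref{entropy} gives (ii). Every density of finite entropy is an $L^1$ limit of such functions with convergent entropies. A second use of lower semicontinuity completes the proof.
\end{proof}

\begin{Remark}
The free field $\mu_0$ has finite entropy with respect to $\mu_\infty$, since $V\in L^1(\mu_0)$. By (ii) and the Csisz\'ar-Kullback inequality, the solution started from the free field and an independent white noise converges to equilibrium in total variation at an exponential rate.
\end{Remark}

\begin{Remark}
In the high temperature phase, (i) passes to every limit in law of the stationary solutions as $\ell\to\infty$, by the same density argument. All such limits, as constructed in~\cite{OTWZ}, are therefore exponentially mixing in time.
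\end{Remark}

\section{Proof of the main result}\label{proof}

We first estimate the curvature. We then treat the variance and the entropy in turn.

\subsection{Bounds on the curvature}\label{curvature}

Let $\bar q=\langle q(x)\rangle$, which does not depend on $x$.

\begin{Lemma}\label{twopoint}
We have $|\bar q|\leq C$ and
\[
\frac c{1+\omega(k)^2}\leq\hat G(k)\leq\frac C{1+\omega(k)^2}\:.
\]
\end{Lemma}

\begin{proof}
Assumption~\ref{lsi} implies the Poincar\'e inequality with constant $\alpha$. Applied to linear functions, it gives $\hat G\leq1/\alpha$. Together with the infrared bound this yields
\[
\hat G\leq(1+\omega^2)^{-1}+C(1+\omega^2)^{-2}\:.
\]
Since $\bar q=\ell^{-2}\sum_k\big(\hat G-(1+\omega^2)^{-1}\big)$, \eqref{sum} gives $\bar q\leq C$.

Integration by parts gives
\[
\langle g(\psi,\ph)\,g(\psi,\nabla U)\rangle=|\psi|^2\:,\qquad\langle g(\psi,\nabla U)^2\rangle=\langle\Ric(\psi,\psi)\rangle\:.
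\]
Take for $\psi$ a real Fourier mode. By the Cauchy-Schwarz inequality,
\[
\hat G(k)\,\big(\omega(k)^2+m+3\lambda\bar q\big)\geq1\:.
\]
Hence $\hat G\geq(\omega^2+C)^{-1}$, and~\eqref{sum} gives $\bar q\geq-C$.
\end{proof}

For $0\leq j\leq n$, let $E_j$ replace a function on $\Lambda$ by its averages over the dyadic squares of side $2^{-j}$. For $j\geq n$ we let $E_j$ be the identity.

\begin{Lemma}\label{tails}
There is $C$ such that, with $\sigma_j=C2^{j/8}$, for all $x\in\Lambda$, $j\geq0$ and $t>0$,
\begin{align}
\mu\big(E_jq(x)-\bar q<-t\big)&\leq e^{-t^2/16\sigma_j^2}\:,\label{lowertail}\\
\mu\big(|E_jq(x)-\bar q|>t\big)&\leq3\,e^{-t/4\sigma_j}\:,\label{twotail}\\
\mu\big(|E_j\ph(x)|>t\big)&\leq2\,e^{-t^2/2\sigma_j}\:.\label{phitail}
\end{align}
\end{Lemma}

\begin{proof}
We may assume $j\leq n$. Let $Q$ be the dyadic square of side $2^{-j}$ containing $x$, and let $X=E_jq(x)-\bar q$. The probability measure proportional to $e^{sX}d\mu$ differs from $\mu$ only by a site-dependent mass, so Lemma~\ref{classical}(i) applies to it. Let $G_s$ be its two-point function, and put
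\[
\sigma(s)^2=|Q|^{-2}\int_Q\int_QG_s(y,z)^2\:.
\]
By the inequalities of H\"older and Hausdorff-Young, Lemma~\ref{twopoint} and~\eqref{sum},
\[
\sigma(0)\leq|Q|^{-1/16}\|G(0,\cdot)\|_{L^{16}}\leq2^{j/8}\Big(\ell^{-2}\sum_k\hat G(k)^{16/15}\Big)^{15/16}\leq\sigma_j\:.
\]

The number $\sigma(s)$ is the Hilbert-Schmidt norm of the non-negative operator $\mathcal G_s$ with kernel $G_s/|Q|$ on $L^2(Q)$. Lemma~\ref{classical}(i) gives
\[
0\leq\frac d{ds}\sigma^2\leq4\,\tr\mathcal G_s^3\leq4\sigma^3\:,\qquad\frac{d^2}{ds^2}\log\langle e^{sX}\rangle\leq2\sigma(s)^2\:.
\]
The first inequality shows that $\sigma(s)\leq2\sigma_j$ for all $s\leq1/4\sigma_j$, including all negative $s$. Since $\langle X\rangle=0$, the second gives
\[
\log\langle e^{sX}\rangle\leq4\sigma_j^2s^2\:,\qquad-\infty<s\leq1/4\sigma_j\:.
\]
Markov's inequality with $s=-t/8\sigma_j^2$ proves~\eqref{lowertail}. With $s=\pm1/4\sigma_j$ it proves~\eqref{twotail}. Finally $\langle(E_j\ph(x))^2\rangle\leq\sigma(0)\leq\sigma_j$, so~\eqref{phitail} follows from Lemma~\ref{classical}(ii).
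\end{proof}

Partition $\Lambda$ into $\ell^2$ unit squares $B$. For functions $a,b$ on $B$ and $J\geq0$ we have
\begin{equation}\label{haar}
\int_Bab=\int_B(E_Ja)\,b+\sum_{j\geq J}\int_B(E_{j+1}a)\,(E_{j+1}-E_j)b\:.
\end{equation}
Moreover, by the $L^1$ Poincar\'e inequality on dyadic squares,
\begin{equation}\label{haar2}
\|(E_{j+1}-E_j)b\|_{L^1(B)}\leq C\min\big(2^{-j}\|\partial b\|_{L^1(B)},\,\|b\|_{L^1(B)}\big)\:.
\end{equation}
Let $K_B=K_B(\ph)$ be the least non-negative number such that
\[
\int_B\big(|\partial\psi|^2+(m+3\lambda q)\psi^2\big)\geq-K_B\int_B\psi^2\qquad\text{for all }\psi\:.
\]

\begin{Lemma}\label{local}
For $t\geq1$ we have $\mu(K_B>Ct)\leq C\exp(-ct^{5/4})$.
\end{Lemma}

\begin{proof}
Choose $J$ with $t^3\leq2^J<2t^3$. Consider the event on which, everywhere in $B$,
\[
E_Jq\geq\bar q-t\:,\qquad|E_jq-\bar q|\leq2^{5j/8}\quad\text{for all }j>J\:.
\]
By~\eqref{lowertail} and~\eqref{twotail}, its complement has probability at most
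\[
4^J\exp(-ct^22^{-J/4})+3\sum_{j>J}4^j\exp(-c2^{j/2})\leq C\exp(-ct^{5/4})\:.
\]
On this event we apply~\eqref{haar} and~\eqref{haar2} with $a=q$ and $b=\psi^2$. With norms in $L^2(B)$, we have $\|\partial b\|_{L^1(B)}\leq C\|\psi\|\,\|\partial\psi\|$. Therefore
\[
\int_Bq\psi^2\geq-(t+C)\|\psi\|^2-C\sum_{j\geq J}2^{-3j/8}\|\psi\|\,\|\partial\psi\|\:.
\]
Young's inequality gives $K_B\leq Ct$.
\end{proof}

\begin{Proposition}\label{integrated}
There is $\kappa\leq C$ such that~\eqref{introcurv} holds for every smooth compactly supported vector field $Z$ on $\M$. Consequently, for all $w$ in the domain of $H$,
\begin{equation}\label{H2}
\|\nabla^2w\|^2\leq2\|Hw\|^2+2\kappa\|\nabla w\|^2\:,
\end{equation}
with norms in $L^2(\mu)$.
\end{Proposition}

\begin{proof}
Let $Z_B$ be the restriction of $Z$ to the sites of $B$, and let $F_B=|Z_B|$. Discarding the bonds between different squares, we obtain
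\[
\Ric(Z,Z)\geq-\sum_BK_BF_B^2\:.
\]
By the entropy inequality and Assumption~\ref{lsi},
\begin{align*}
\langle K_BF_B^2\rangle&\leq\frac\alpha4\,\mathrm{Ent}_\mu(F_B^2)+\frac\alpha4\,\langle F_B^2\rangle\log\langle e^{4K_B/\alpha}\rangle\\
&\leq\frac12\langle|\nabla F_B|^2\rangle+\kappa\langle F_B^2\rangle\:,
\end{align*}
where $\kappa\leq C$ by Lemma~\ref{local}. Now $|\nabla F_B|\leq|\nabla Z_B|$, and
\[
\sum_B|\nabla Z_B|^2=|\nabla Z|^2\:,\qquad\sum_BF_B^2=|Z|^2\:.
\]
Summing over $B$ therefore proves~\eqref{introcurv}, with no loss in the volume. For $w\in C_c^\infty$, \eqref{H2} follows from~\eqref{bochner} with $Z=\nabla w$. It extends to the domain of $H$ because $C_c^\infty$ is a core.
\end{proof}

The next result is the nonlinear counterpart of Proposition~\ref{integrated}.

\begin{Proposition}\label{convex}
There is a function $R\geq0$ on $\M$, with $\langle R\rangle\leq C\ell^2$, such that for all $\ph,\psi\in\M$
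\begin{equation}\label{bregman}
U(\ph)-U(\ph+\psi)+g\big(\nabla U(\ph+\psi),\psi\big)\geq-R(\ph)\:.
\end{equation}
\end{Proposition}

\begin{proof}
The left hand side equals
\begin{equation}\label{expand}
\int_\Lambda\Big(\frac12|\partial\psi|^2+\frac{3\lambda}4\psi^4+\frac m2\psi^2+\frac{3\lambda}2q\psi^2+2\lambda\ph\psi^3\Big)\:.
\end{equation}
Fix $B$ and put
\[
Y=1+\int_B\big(|\partial\psi|^2+\psi^4\big)\:,\qquad[a]_B=\sup_{j\geq0}2^{-5j/8}\|E_ja\|_{L^\infty(B)}\:.
\]
For $b=\psi^2$ and for $b=\psi^3$, H\"older's inequality gives $\|b\|_{L^1(B)}\leq Y^{3/4}$ and $\|\partial b\|_{L^1(B)}\leq CY$. The right hand side of~\eqref{haar2} is then at most $C2^{-3j/4}Y^{15/16}$. Thus~\eqref{haar} with $J=0$ yields
\[
\Big|\int_Bab\Big|\leq C\,[a]_B\,Y^{15/16}\:.
\]
Discard again the bonds between different squares. The contribution of $B$ to~\eqref{expand} is at least
\[
c(Y-1)-C\big(1+[q]_B+[\ph]_B\big)Y^{15/16}\geq-C\big(1+[q]_B+[\ph]_B\big)^{16}\:.
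\]
By~\eqref{twotail}, \eqref{phitail} and a union bound over the dyadic squares in $B$, the sixteenth moments of $[q]_B$ and $[\ph]_B$ are at most $C$. Summing over $B$ completes the proof.
\end{proof}

\subsection{Evolution of the modified variance}

In this subsection we prove~\eqref{L2}. Norms and scalar products are those of $L^2(\nu)$. Let $f=h-1$, let $\Pi$ denote the Gaussian average over $p$, and let $f^\perp=f-\Pi f$. By the Gaussian Poincar\'e inequality,
\begin{equation}\label{dvar}
\frac d{dt}\|f\|^2=-2\gamma\|\nabla_pf\|^2\leq-2\gamma\|f^\perp\|^2\:.
\end{equation}
Define the modified gradient and the mixed term by
\[
w=(\alpha+H)^{-1}\Pi f\:,\qquad\A f=\nabla w\:,\qquad\I_{xp}[f]=\int g(\A f,\nabla_pf)\,d\nu\:.
\]
Integration by parts in $p$ gives $\I_{xp}=(p\cdot\nabla w,f^\perp)$. The function $\Pi f$ has mean zero and $H$ has a spectral gap of at least $\alpha$. By the spectral theorem,
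\begin{equation}\label{spectral}
\|\nabla w\|\leq\frac{\|\Pi f\|}{2\sqrt\alpha}\:,\qquad\|Hw\|\leq\|\Pi f\|\:,\qquad(Hw,\Pi f)\geq\frac12\|\Pi f\|^2\:.
\end{equation}
In particular
\begin{equation}\label{mixedsize}
|\I_{xp}|\leq\frac{\|\Pi f\|\,\|f^\perp\|}{2\sqrt\alpha}\leq\frac{\|f\|^2}{4\sqrt\alpha}\:.
\end{equation}

\begin{Lemma}\label{dmixed}
With $M=\sqrt{4+\kappa/\alpha}+\gamma/(2\sqrt\alpha)$, we have for $t>0$
\[
\frac d{dt}\I_{xp}[f]\leq-\frac14\|\Pi f\|^2+(M^2+1)\|f^\perp\|^2\:.
\]
\end{Lemma}

\begin{proof}
Let $\jmath=\Pi(pf)$. Then $\partial_t\Pi f=\nabla^*\jmath$, and $\|\jmath\|\leq\|f^\perp\|$ by Bessel's inequality. We also have
\[
T(p\cdot\nabla w)=\nabla^2w:(p\otimes p-\mathrm{Id})-Hw\:,\qquad L(p\cdot\nabla w)=-p\cdot\nabla w\:.
\]
These identities hold for $w\in C_c^\infty$, and by~\eqref{H2} they extend in weak form to the domain of $H$. Since $T$ is antisymmetric and $L$ is symmetric,
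\begin{align*}
\frac d{dt}\I_{xp}={}&-(Hw,\Pi f)+\big(\nabla^2w:(p\otimes p-\mathrm{Id}),f^\perp\big)\\
&-\gamma\,\I_{xp}+\big(\nabla(\alpha+H)^{-1}\nabla^*\jmath,\jmath\big)\:.
\end{align*}
The last term is at most $\|\jmath\|^2$. By~\eqref{H2} and~\eqref{spectral},
\[
\|\nabla^2w:(p\otimes p-\mathrm{Id})\|^2=2\|\nabla^2w\|^2\leq(4+\kappa/\alpha)\|\Pi f\|^2\:.
\]
Using~\eqref{spectral} and~\eqref{mixedsize} for the other two terms, we obtain
\[
\frac d{dt}\I_{xp}\leq-\frac12\|\Pi f\|^2+M\|\Pi f\|\,\|f^\perp\|+\|f^\perp\|^2\:.
\]
The claim follows from Young's inequality.
\end{proof}

Now set
\[
\E_2=k\|f\|^2+\I_{xp}[f]\:,\qquad k=\frac{M^2+2}{2\gamma}\:.
\]
Since $M^2+2\geq6+\gamma^2/4\alpha$, we have $k\geq1/\sqrt\alpha$. By~\eqref{mixedsize},
\[
\frac34k\|f\|^2\leq\E_2\leq\frac54k\|f\|^2\:.
\]
By~\eqref{dvar} and Lemma~\ref{dmixed},
\[
\frac d{dt}\E_2\leq-\frac14\|f\|^2\leq-\frac{\E_2}{5k}\:.
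\]
Thus $\|f(t)\|\leq2e^{-t/10k}\|f(0)\|$. As $k\leq C(1+\gamma^2)/\gamma$, this proves~\eqref{L2}.

\subsection{A differential inequality for the modified entropy}

Assume for the moment that $h_{\rm in}$ is bounded above and below by positive constants. The same bounds hold for $h(t)$, and
\[
\frac d{dt}\D=-\gamma\,\I_{pp}\:.
\]
Let $\rho$ be the Lebesgue density of the law of $\ph$ at time $t$. Let $u$ and $\Theta$ be the conditional mean and the conditional covariance of $p$ given $\ph$. Both are smooth and bounded, and $\Theta$ is uniformly positive definite.

Write $\D=\D_\ph+\D_p$, where $\D_\ph$ is the entropy of $\rho$ relative to $\mu$ and $\D_p$ is the conditional entropy of $p$. Gaussians maximize the Shannon entropy at given mean and covariance. Together with the Gaussian logarithmic Sobolev inequality, this gives
\begin{equation}\label{gauss}
\int\big(|u|^2+\tr\Theta-N-\log\det\Theta\big)\rho\leq2\D_p\leq\I_{pp}\:.
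\end{equation}

Let $S$ be the optimal map from $\rho$ to $\mu$ for the quadratic cost. It is the gradient of a convex function. Its distributional derivative is therefore a non-negative matrix-valued measure, whose absolutely continuous part we denote by $DS$. The Monge-Amp\`ere equation
\begin{equation}\label{MA}
\log\det DS=\log\frac{d\rho}{d\mu}-U+U\circ S
\end{equation}
holds almost everywhere; see~\cite[Th.~2.12 and~4.8]{VilOT}. In this subsection the modified gradient is $\A h=\ph-S(\ph)$, and we put
\[
\Psi=\frac12\int|\A h|^2\rho\:,\qquad\I_{xp}[h]=\int g(\A h,\nabla_ph)\,d\nu=\int g(\A h,u)\,\rho\:.
\]

\begin{Lemma}\label{dixp}
The function $\Psi$ is locally semiconcave on $(0,\infty)$, and $\Psi'=\I_{xp}$ almost everywhere. In the sense of measures,
\begin{equation}\label{psi}
\Psi''+\gamma\Psi'\leq-\D+\frac32\,\I_{pp}+\langle R\rangle\:.
\end{equation}
\end{Lemma}

\begin{proof}
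Let $a=\partial_tu+u\cdot\nabla u$. The first two moments of~\eqref{maineq} give
\begin{equation}\label{moments}
\partial_t\rho+\mathrm{div}(\rho u)=0\:,\qquad\rho a=-\mathrm{div}(\rho\Theta)-\rho\nabla U-\gamma\rho u\:.
\end{equation}
By the regularity recalled in Section~\ref{setup} and the bounds on $h$, the norm $\|a\|_{L^2(\rho)}$ is finite and continuous for $t>0$.

Fix $t_1>0$ and let $X_t$ be the flow of the bounded smooth field $u$, with $X_{t_1}=\mathrm{id}$. It carries $\rho(t_1)$ to $\rho(t)$. The acceleration $\ddot X_t=a(t,X_t)$ is pointwise continuous in $t$ and has a continuous norm in $L^2(\rho(t_1))$. Hence $t\mapsto X_t$ is of class $C^2$ in that space. Moreover
\[
\Psi(t)=\min_Y\frac12\|X_t-Y\|^2_{L^2(\rho(t_1))}\:,
\]
where $Y$ ranges over the maps with law $\mu$, and the minimum is attained at $Y=S\circ X_t$. The functions being minimized have locally bounded second derivatives in $t$, uniformly in $Y$. So $\Psi$ is locally semiconcave, and the singular part of $\Psi''$ is non-positive. At almost every $t$, comparison with the minimizer gives
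\begin{equation}\label{second}
\Psi'=\int g(\ph-S,u)\,\rho\:,\qquad\Psi''\leq\int\big(|u|^2+g(\ph-S,a)\big)\rho\:.
\end{equation}

We insert~\eqref{moments} and integrate by parts with a cutoff. The cutoff error vanishes in the limit because $\Theta$ is bounded and $S\in L^2(\rho)$. The singular part of the derivative of $S$ has a favourable sign. Thus
\[
-\int g\big(\ph-S,\mathrm{div}(\rho\Theta)\big)\leq\int\big(\tr\Theta-\Theta:DS\big)\rho\:.
\]
Applying $s\geq1+\log s$ to the eigenvalues of $\Theta^{1/2}DS\,\Theta^{1/2}$, we get
\[
\Theta:DS\geq N+\log\det\Theta+\log\det DS\:.
\]
Together with~\eqref{MA}, \eqref{gauss} and~\eqref{second}, this yields
\[
\Psi''+\gamma\Psi'\leq2\D_p-\D_\ph-\int\big(U(S)-U(\ph)+g(\nabla U(\ph),\ph-S)\big)\rho\:.
\]
By Proposition~\ref{convex}, applied at the point $S$ with $\psi=\ph-S$, the last integrand is at least $-R(S)$. Since $S$ has law $\mu$, we have $\int R(S)\rho=\langle R\rangle$. Finally,
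\[
2\D_p-\D_\ph=3\D_p-\D\leq\frac32\I_{pp}-\D\:,
\]
which proves~\eqref{psi}.
\end{proof}

Define the modified entropy
\[
\E=k\,\D+\I_{xp}+\gamma\Psi\:,\qquad k=\frac3{2\gamma}+\frac2{\sqrt\alpha}\:.
\]
By the theorem of Otto and Villani~\cite{OV}, Assumption~\ref{lsi} implies $\Psi\leq\D_\ph/\alpha$. Since $\tr\Theta-N-\log\det\Theta\geq0$, \eqref{gauss} then gives
\[
|\I_{xp}|\leq\sqrt{2\D_p}\,\sqrt{2\D_\ph/\alpha}\leq\frac{\D}{\sqrt\alpha}\:.
\]
Hence $\frac k2\D\leq\E\leq k'\D$ with $k'=\frac32k+\gamma/\alpha$. By Lemma~\ref{dixp},
\[
\frac d{dt}\E\leq-\D+\langle R\rangle\leq-\frac{\E}{k'}+C\ell^2
\]
in the sense of measures. Gr\"onwall's inequality and the continuity of $\D$ in time give
\[
\D[h(t)]\leq\frac{2k'}k\big(e^{-t/k'}\D[h_{\rm in}]+C\ell^2\big)\:.
\]
A general datum of finite entropy is approximated by truncating it above and below and normalizing. The initial entropies converge and the solutions converge in $L^1(\nu)$. By lower semicontinuity, \eqref{defect} follows.

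\subsection{Completion of the proof}

It remains to prove~\eqref{entropy}. Let $P$ be the solution operator of~\eqref{maineq} at time $t_0$, and let $D=C_\gamma\ell^2$ be the additive constant in~\eqref{defect}. By~\eqref{L2} and~\eqref{defect}, $P$ satisfies the hypotheses of Lemma~\ref{tight} in Appendix~\ref{removal} for some $t_0\leq C_\gamma\ell^2$. Therefore $\D[h(t+t_0)]\leq\frac12\D[h(t)]$ for all $t\geq0$. Since the entropy is non-increasing, we obtain
\[
\D[h(t)]\leq2\cdot2^{-t/t_0}\,\D[h_{\rm in}]\:.
\]
This completes the proof of Theorem~\ref{maintheo}.

\appendix

\section{Appendix: The continuum limit}\label{limit}

Fix $\ell$ and let $\eps\to0$, with a lattice mass $m_\eps\to m$. We identify a field with its sequence of coefficients in the real Fourier basis $(e_k)$, setting the missing coefficients equal to zero. Sequences carry the product topology.

We use the classical theory of the lattice approximation~\cite{GRS,GJ}. Construct the lattice and continuum free fields from the same Gaussian Fourier variables. Then the lattice Wick powers, tested against any $e_k$, converge in every $L^r$ with $r<\infty$. So do the densities of the interacting measures with respect to the free ones. We also use that the Wick powers of the continuum free field are limits of Hermite polynomials of the mollified field in $W^{-\delta/2,\infty}$, and that their norms in this space have all moments.

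\begin{Proposition}\label{conv}
The stationary solutions of~\eqref{sde} converge in law, locally uniformly in time, to the solution of~\eqref{wave} with initial law $\nu_\infty$.
\end{Proposition}

\begin{proof}
Let $\mathcal N_k^\eps=\int_\Lambda(\ph^3-3c_\eps\ph)e_k$ and $\mathcal N_k=\int\wick{\ph^3}\,e_k$. The facts just recalled imply that $\nu\to\nu_\infty$ weakly and that $\mathcal N_k^\eps$ is bounded in $L^2(\mu)$. They also imply that for each $\eta>0$ there is a bounded continuous function $F$ of finitely many modes with
\begin{equation}\label{approx}
\limsup_{\eps\to0}\|\mathcal N^\eps_k-F\|_{L^1(\mu)}\leq\eta\:,\qquad\|\mathcal N_k-F\|_{L^1(\mu_\infty)}\leq\eta\:.
\end{equation}

By stationarity, the drift of each Fourier mode in~\eqref{sde} is bounded in $L^2$ uniformly in $t$ and $\eps$. Hence the laws of $(\ph,p,W)$ are tight. In any limit, $(\ph,p)$ is stationary with marginal $\nu_\infty$, and $W$ is a cylindrical Wiener process independent of the initial data. By~\eqref{approx} and stationarity, the time integrals of the nonlinear term pass to the limit. So the limit satisfies~\eqref{wave} mode by mode, with $\wick{\ph^3}$ the Wick cube of $\ph(t)$.

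Let $z$ be the linear solution with the same data and noise, and let $v=\ph-z$. By stationarity, $\ph$ and $\wick{\ph^3}$ belong almost surely to $L^2_{\rm loc}([0,\infty);H^{-\delta})$. The Duhamel operator of the wave equation gains one derivative, so $v\in C_tH^{1-\delta}$.

The product of $\mu_0$ with white noise is invariant for the linear equation. Thus, for every $t$, the laws of both $z(t)$ and $\ph(t)$ are absolutely continuous with respect to $\mu_0$. For small $\delta$, Sobolev's inequality shows that the right hand side of~\eqref{dpd} is locally Lipschitz in
\[
(v,z,\wick{z^2},\wick{z^3})\in H^{1-\delta}\times(W^{-\delta/2,\infty})^3\:,
\]
with values in $H^{-\delta}$. We may therefore remove the mollification in the binomial formula for Hermite polynomials, and obtain
\[
\wick{\ph^3}=v^3+3zv^2+3\,\wick{z^2}\,v+\wick{z^3}\:.
\]
Hence $v$ is a global solution of~\eqref{dpd}. The same Lipschitz bound and Gr\"onwall's inequality show that $v$ is determined by $z$. The limit is therefore unique and is the solution of~\eqref{wave}.
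\end{proof}

\section{Appendix: Removal of the additive constant}\label{removal}

\begin{Lemma}\label{tight}
Let $D\geq1$ and let $P$ be a Markov operator which preserves $\nu$. Suppose that
\[
\D[Ph]\leq\frac1{128}\D[h]+D\:,\qquad\|Pf\|_{L^2(\nu)}\leq\eta\,\|f\|_{L^2(\nu)}
\]
for all probability densities $h$ and all $f$ of mean zero. There is a universal constant $C_0$ such that, if $\eta\leq e^{-C_0D}$, then $\D[Ph]\leq\frac12\D[h]$ for all probability densities $h$.
\end{Lemma}

\begin{proof}
All integrals are with respect to $\nu$. Let $\Phi(s)=s\log s-s+1$, so that $\D=\D[h]=\int\Phi(h)$. Let $J$ be the least positive integer with $(D+3+J)2^{-J}\leq1/64$. Then $2^J$ is at most a universal multiple of $D$. Put $M=\exp(2^J)$ and decompose $h=1+a+b$, where
\[
a=h\mathbf 1_{\{h<M\}}-1\:,\qquad b=\sum_{j\geq J}b_j\:,\qquad b_j=h\mathbf 1_{\{2^j\leq\log h<2^{j+1}\}}\:.
\]
Let $\beta_j=\int b_j$ and $\beta=\sum_j\beta_j\leq1$.

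For $s\geq M$ we have $\Phi(s)\geq\frac12s\log s$, and for $s\leq M$ we have $\Phi(s)\geq(s-1)^2/2M$. Hence
\begin{equation}\label{levels}
\sum_{j\geq J}2^j\beta_j\leq2\D\:,\qquad\int a^2\leq2M\D\:.
\end{equation}
As $\int a=-\beta$, it follows that
\begin{equation}\label{small}
\int(Pa)^2\leq\beta^2+\eta^2\int a^2\leq\big(2^{1-J}+2M\eta^2\big)\D\:.
\end{equation}

Fix $j$ with $\beta_j>0$. Put $g_j=Pb_j$, $s=2^{j+1}$ and $r=\log(1/\beta_j)\geq0$. The density $b_j/\beta_j$ has entropy at most $s+r$. By hypothesis,
\[
\int g_j\log^+\frac{g_j}{\beta_j}\leq\beta_j\Big(\frac{s+r}{128}+D+1\Big)\:.
\]
Since $P$ is Markov, $\log g_j\leq s$. On $\{g_j\geq1\}$ we therefore have
\[
\log g_j\leq\frac s{s+r}(\log g_j+r)=\frac s{s+r}\log\frac{g_j}{\beta_j}\:.
\]
Consequently
\[
\int g_j\log(1+g_j)\leq\beta_j\Big(\frac s{128}+D+2\Big)\:.
\]
We now use the convexity of $t\mapsto t\log(1+t)$, with the weights $2^{J-1-j}$, $j\geq J$. Together with~\eqref{levels}, it gives
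\begin{align}
\int Pb\,\log(1+Pb)&\leq\sum_{j\geq J}\int g_j\big(\log(1+g_j)+j\big)\nonumber\\
&\leq\Big(\frac1{32}+2(D+2+J)2^{-J}\Big)\D\:.\label{large}
\end{align}

Finally, $\Phi(1+y)\leq y^2$ for $y\geq-1$, and $\Phi(1+y)\leq y\log(1+y)$ for $y\geq0$. Distinguishing the cases $t\leq|y|$ and $t>|y|$, we obtain
\[
\Phi(1+y+t)\leq4y^2+4t\log(1+t)\:,\qquad y\geq-1\:,\ t\geq0\:.
\]
Take $y=Pa$ and $t=Pb$. By~\eqref{small}, \eqref{large} and the choice of $J$,
\[
\D[Ph]\leq\Big(\frac14+8M\eta^2\Big)\D\:.
\]
The claim follows as soon as $\eta^2\leq1/(32M)$.
\end{proof}

\end{document}
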